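\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Gaussian free field limit for the cycles of planar\\ Mallows permutation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In one dimension, the weight $e^{-\beta|x|}$ that Mallows permutation model with the $L^1$ distance gives to a jump is the hitting probability of a killed simple random walk. We study the random permutation of $\Z^2$ whose jumps are weighted by the same hitting probability, together with a class of reflection positive weights that contains it.

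We show that for every $\beta>0$, the total winding number of the cycles converges to a deterministic multiple of the Gaussian free field, and that only cycles of macroscopic diameter contribute to the limit. The multiple is positive below a critical value of $\beta$ and zero above it. The proof of convergence uses neither a small parameter nor an exact solution, and it covers the critical point. It rests on reflection positivity in four directions.
\end{abstract}

\section{Introduction}

A spatial random permutation is a random permutation of a set of points in which long jumps are penalized. The central question about such a model is what its large cycles look like. Mallows permutation model with the $L^1$ distance gives $\sigma\in S_n$ the weight $\prod_x e^{-\beta|\sigma(x)-x|}$. For $\beta\le1$, Zhong \cite{Zho} showed that the cycle through a given point has expected length of order $\min\{\beta^{-2},n\}$, which settles the one-dimensional case of a conjecture of Fyodorov and Muirhead \cite{FM}. See \cite{GP,DH} for related results on the line. In dimension three and higher, macroscopic cycles are expected \cite{GRU}, and reflection positivity has given long-range order for several classes of weights \cite{Tag,KTW}.

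The plane is the borderline case. Betz \cite{Bet} found numerical evidence for a Kosterlitz--Thouless phase with fractal cycles, and suggested a connection with conformally invariant curves. In this paper, we prove a conformally invariant scaling limit for a planar version of the $L^1$ model.

Let $K:\Z^2\to[0,\infty)$ satisfy $K(0)=1$. For finite $\Lambda\subset\Z^2$ and a permutation $\sigma$ of $\Lambda$ (extended by the identity), let
\[
\PP_\Lambda(\sigma)=Z_\Lambda^{-1}\prod_{x\in\Lambda}K(\sigma(x)-x).
\]
Our main example is
\begin{equation}\label{green}
K_\beta(x):=\E\big[(\cosh\beta)^{-T_x}\big],\qquad\beta>0,
\end{equation}
where $T_x$ is the hitting time of $x$ by simple random walk started at $0$. By the Markov property, $-\beta^{-1}\log K_\beta(x-y)$ is a metric, the Green metric, so this is a Mallows model. On $\Z$, formula \eqref{green} gives exactly $e^{-\beta|x|}$. Our results hold for the following class of weights.

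\begin{definition}
A \textbf{mirror} is a line through a point of $\Z^2$ that is parallel to an axis or to a diagonal. The weight $K$ is \textbf{admissible} if the following two conditions hold.
\begin{itemize}
\item[(a)] $K=G/G(0)$ with $G=\sum_{j\ge0}Q^{*j}$. Here $Q:\Z^2\to[0,\infty)$ has the symmetries of the square, decays exponentially, and satisfies $Q(0)=0$ and $\sum_xQ(x)<1$.
\item[(b)] Let $\theta$ be the reflection in a mirror, and let $H$ be an open half-plane bounded by it. Then $(K(x-\theta y))_{x,y\in\overline H\cap\Z^2}$ is positive semidefinite.
\end{itemize}
\end{definition}

Every $K_\beta$ is admissible, and so is every mixture $\int K_\beta\,\mu(d\beta)$ with $\mu$ a probability measure supported away from $0$ (Lemma \ref{examples}). For admissible $K$, the measures $\PP_\Lambda$ converge as $\Lambda\uparrow\Z^2$ to a measure $\PP$ on permutations of $\Z^2$ (Proposition \ref{limit}).

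\begin{definition}
Draw the oriented segment from $x$ to $\sigma(x)$ for every $x$. The \textbf{winding field} $h$ is the function on the complement of these segments that is locally constant and increases by one across each segment, from its right to its left. It is defined up to an additive constant. We write $\mathcal C_x(\sigma)$ for the cycle containing $x$, and $h^{\le r}(z)$ for the sum of the winding numbers around $z$ of the cycles of diameter at most $r$.
\end{definition}

Thus $h$ is the sum of the winding numbers of all the cycles, taken modulo constants.

Free field limits are known for planar dimers \cite{Ken}, which include nearest-neighbor permutations without fixed points, and for convex gradient models \cite{NS}. Renormalization gives them in perturbative regimes, such as weakly non-planar dimers \cite{GRT} and the discrete Gaussian model at high temperature \cite{BPR}. In our model the jumps are unbounded and cross freely, and there is no small parameter. The closest earlier work is that of Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} on the six-vertex model (see also \cite{ADHLM}). From it we take the idea that a spectral representation can force the limit to be harmonic. There, rotation invariance is an input that comes from integrability. Here it is deduced from the diagonal mirrors. Axis and diagonal spectral representations were previously used together in \cite{ADC}.

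We use the following notation. The letters $C,c$ denote positive constants that may depend on $K$ and on the test functions in use. We write $e_1,e_2$ for the standard basis, $\|\cdot\|_p$ for $L^p$ norms, and $\nabla^\perp:=(-\partial_2,\partial_1)$. The orthogonal projection of $L^2(\R^2;\R^2)$ onto divergence-free fields is denoted by $\Pi$.

\subsection{Main results}

Our first theorem identifies the scaling limit of the winding field.

\begin{theorem}\label{main}
Let $K$ be admissible, and let $\sigma$ be drawn from $\PP$. There is a constant $\kappa=\kappa(K)\in[0,\infty)$ such that for every $f\in C_c^\infty(\R^2)$ with $\int f=0$, as $n\to\infty$,
\[
\int h(nz)f(z)\,dz\ \xrightarrow{d}\ N\Big(0,\ \frac{\kappa}{2\pi}\iint f(z)f(z')\log\frac1{|z-z'|}\,dz\,dz'\Big).
\]
The convergence is joint in $f$, and all moments converge.
\end{theorem}

That is, $h(n\,\cdot)$ converges to $\sqrt\kappa$ times the Gaussian free field. The second theorem says that this field is produced by macroscopic cycles.

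\begin{theorem}\label{cycles}
In the setting of Theorem \ref{main}, for $1/n\le\eps\le1$,
\[
\E\Big[\Big(\int h^{\le\eps n}(nz)f(z)\,dz\Big)^2\Big]\le C\eps^2 .
\]
If $\kappa>0$, then for every nonempty open $U\subset\R^2$ and every $\eps\in(0,1]$,
\[
\limsup_{n\to\infty}\PP\big(\diam\mathcal C_x(\sigma)\le\eps n\text{ for all }x\in nU\cap\Z^2\big)\le C_U\,\eps^{2/3}.
\]
\end{theorem}

The third theorem shows that $\kappa$ undergoes a phase transition.

\begin{theorem}\label{transition}
There is an absolute constant $C_*$ such that the following hold for admissible weights.
\begin{itemize}
\item[(a)] If $\sum_{x\ne0}K(x)<1$, then $\kappa=0$.
\item[(b)] $\kappa$ is a nondecreasing function of $Q$.
\item[(c)] If $Q(e_1)G(0)\ge C_*$, then $\kappa>0$.
\end{itemize}
In particular, there is $\beta_c\in(0,\infty)$ such that $\kappa(K_\beta)>0$ for $\beta<\beta_c$ and $\kappa(K_\beta)=0$ for $\beta>\beta_c$.
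\end{theorem}

The planar weights $e^{-\beta|x|}$ and $e^{-\beta|x|^2}$ are not covered by these theorems. We also do not compute $\kappa$ or identify the scaling limit of an individual cycle.

\section{Gaussian representation and preliminary results}

Section \ref{gauss} derives an inequality for permanents, and Section \ref{prelim} collects the properties of $\PP$ that we need. From now on, $K$ is admissible.

\subsection{Gaussian representation}\label{gauss}

We identify functions on $\Z^2$ with convolution matrices, so $K^{-1}=G(0)(I-Q)$ is positive definite. As in \cite{FM}, let $\phi$ be the circular complex Gaussian field with $\E[\phi_x\bar\phi_y]=K(x-y)$. For a matrix $B$ and $S,T\subseteq\Lambda$ with $|S|=|T|$, let $Z_\Lambda(B;S,T)$ be the permanent of $B$ with rows in $\Lambda\setminus S$ and columns in $\Lambda\setminus T$. If $\psi$ is a linear image of $\phi$ and $B_{xy}=\E[\psi_x\bar\phi_y]$, Wick's formula reads
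\begin{equation}\label{wick}
Z_\Lambda(B;S,T)=\E\Big[\prod_{x\in\Lambda\setminus S}\psi_x\prod_{y\in\Lambda\setminus T}\bar\phi_y\Big].
\end{equation}

\begin{lemma}\label{permanent}
Let $a(x,y)=-a(y,x)$ be real, and let $Ke^a$ be the matrix with entries $K(x-y)e^{a(x,y)}$. Then
\[
Z_\Lambda(Ke^a;S,T)\le Z_\Lambda\exp\Big(C\sum_{x,y}K(x-y)\sinh^2a(x,y)\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $a$ vanishes outside $\Lambda^2$. Put $p(B):=\max_{S,T}|Z_\Lambda(B;S,T)|$ and $|B|_1:=\sum_{x,y}|B_{xy}|$. Expanding the permanent of a sum gives
\begin{equation}\label{expand}
p(B+B')\le p(B)\prod_x\Big(1+\sum_y|B'_{xy}|\Big)\le p(B)e^{|B'|_1}.
\end{equation}
Since $K(0)=1$, we have $Z_\Lambda(K;S,S)\le Z_\Lambda$. Hence $p(K)=Z_\Lambda$ by \eqref{wick} and the Cauchy--Schwarz inequality.

Let $M_{xy}:=K(x-y)\sinh a(x,y)$ and $\psi:=\phi+MK^{-1}\phi$. The covariance of $\psi$ with $\phi$ is $K+M$. As $M^{T}=-M$, the covariance of $\psi$ with itself is $K+MK^{-1}M^T$. Moreover,
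\[
|MK^{-1}M^T|_1\le C\sum_y\Big(\sum_x|M_{xy}|\Big)^2\le C\sum_{x,y}K(x-y)\sinh^2a(x,y).
\]
By \eqref{wick}, the Cauchy--Schwarz inequality and \eqref{expand},
\[
p(K+M)^2\le p(K+MK^{-1}M^T)\,p(K)\le Z_\Lambda^2\,e^{|MK^{-1}M^T|_1}.
\]
The entries of $Ke^a-K-M$ are $K(\cosh a-1)\le K\sinh^2a$, so one more use of \eqref{expand} finishes the proof.
\end{proof}

The case $a=0$ gives, for distinct $x_1,\dots,x_j$,
\begin{equation}\label{jump}
\PP_\Lambda(\sigma(x_i)=y_i\text{ for all }i)\le\prod_iK(x_i-y_i).
\end{equation}
We call the events in \eqref{jump}, with the $y_i$ also distinct, cylinder events.

\subsection{Preliminary results}\label{prelim}

\begin{lemma}\label{examples}
The weights $K_\beta$, and their mixtures over $\beta\ge\beta_0>0$, are admissible.
\end{lemma}

\begin{proof}
For $K_\beta$, condition (a) holds with $Q(x)=\one_{|x|=1}/(4\cosh\beta)$. A nearest-neighbor path from $x\in\overline H$ to $\theta y\in\theta\overline H$ visits the mirror. Cutting it at its first and last visits gives $G(x-\theta y)=\sum_{z,z'}\pi(x,z)G(z-z')\pi(y,z')$, where $\pi(x,z)$ is the weight of paths from $x$ that first meet the mirror at $z$. This proves (b), which passes to mixtures.

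A mixture equals $\sum_jw_jP^j$, where $P$ is the simple random walk kernel and $(w_j)$ is log-convex and decays exponentially. By Kaluza's theorem \cite{Kal}, $\sum_jw_jt^j=w_0(1-\sum_{j\ge1}c_jt^j)^{-1}$ with $c_j\ge0$. Then $c_j\le w_j/w_0$ and $\sum_jc_j<1$. With $Q':=\sum_jc_jP^j$, condition (a) holds for $Q(x)=\one_{x\neq0}Q'(x)/(1-Q'(0))$.
\end{proof}

The next proposition is proved in the appendix.

\begin{proposition}\label{limit}
As $\Lambda\uparrow\Z^2$, $\PP_\Lambda$ converges on cylinder events to a probability measure $\PP$ on permutations of $\Z^2$. It is invariant under $\sigma\mapsto\sigma^{-1}$ and under the symmetries of $\Z^2$, and it is mixing under translations.
\end{proposition}

Consider a mirror with reflection $\theta$ and open half-plane $H$. Let $\mathcal F_H$ be generated by the events $\{\sigma(x)=y\}$ with $x,y\in H$. For a complex random variable $U$, put
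\[
(\Theta U)(\sigma):=U(\theta\sigma^{-1}\theta),\qquad\cN(U):=\E\big[U\,\overline{\Theta U}\big]\in\R .
\]
The following is reflection positivity (see \cite{FILS}), in a form that tolerates errors.

\begin{proposition}\label{RP}
Assume that $\|U\|_2,\|U'\|_2\le C$, that $U$ is within $L^2$ distance $\delta$ of $L^2(\mathcal F_H)$, and that $U'$ is within $L^2$ distance $\delta$ of $L^2(\mathcal F_{\theta H})$. Then $\cN(U)\ge-C\delta$, and for $0<t\le1$,
\begin{equation}\label{CS}
2\,|\E[UU']|\le t\,\cN(U)+t^{-1}\cN(U')+Ct^{-1}\delta .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to show that $\cN\ge0$ on $L^2(\mathcal F_H)$. The claims then follow from the Cauchy--Schwarz inequality for this form, applied to the projections of $U$ and $U'$.

On $\overline H\cap\Z^2$, the matrix $K(x-\theta y)$ is positive semidefinite. So is $K(x-y)-K(x-\theta y)$, which is half the covariance of $\phi-\phi\circ\theta$. Hence on this set $(\phi,\phi\circ\theta)$ has the law of $(\eta+\zeta,\eta+\zeta')$, where $\eta,\zeta,\zeta'$ are independent, and $\zeta,\zeta'$ have the same law and vanish on the mirror.

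Let $U$ be a linear combination of indicators of cylinder events in $H$, and let $\Lambda=\theta\Lambda$ be large. By \eqref{wick}, there is a polynomial $R$ in the variables $\phi_x,\bar\phi_x$, $x\in H$, such that
\[
Z_\Lambda\E_\Lambda[U\overline{\Theta U}]
=\E\Big[R(\phi)\overline{R(\phi\circ\theta)}\prod_{x\in\Lambda\cap\partial H}|\phi_x|^2\Big]
=\E\Big[\big|\E[R(\eta+\zeta)\,|\,\eta]\big|^2\prod_{x\in\Lambda\cap\partial H}|\eta_x|^2\Big]\ge0 .
\]
Let $\Lambda\uparrow\Z^2$, and note that such $U$ are dense in $L^2(\mathcal F_H)$.
\end{proof}

For a bounded Borel vector field $A$ with compact support, define the \textbf{flux}
\[
J(A):=\sum_{x\in\Z^2}\int_{[x,\sigma(x)]}A\cdot dl .
\]
By \eqref{jump}, almost surely finitely many terms are nonzero. Let $J_H(A)$ be the same sum restricted to $x,\sigma(x)\in H$. We also set
\[
A_n(z):=n^{-1}A(z/n),\qquad A^*(z):=\sup_{z+[0,1)^2}|A|,\qquad\|A\|_*^2:=\sum_{z\in\Z^2}A^*(z)^2 .
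\]
If $A$ is Riemann integrable, then $\|A_n\|_*\to\|A\|_2$. Every $f\in C_c^\infty$ with $\int f=0$ is the curl of some $A\in C_c^\infty$. For such a pair, Stokes' theorem and Plancherel's theorem give
\begin{equation}\label{stokes}
J(A_n)=\int h(nz)f(z)\,dz,\qquad\|\Pi A\|_2^2=\frac1{2\pi}\iint f(z)f(z')\log\frac1{|z-z'|}\,dz\,dz' .
\end{equation}
Finally, $\Theta J(A)=J(A^\theta)$, where $A^\theta(z)$ is $A(\theta z)$ with the sign of its component parallel to the mirror reversed.

\begin{proposition}\label{moments}
Under $\PP$ and under every $\PP_\Lambda$, we have $\E\exp(c|J(A)|/\|A\|_*)\le C$. In particular, $\|J(A)\|_4\le C\|A\|_*$. If $A$ vanishes outside $\overline H$, then
\[
\|J(A)-J_H(A)\|_4^2\le C\sup|A|^2+C\sum_{z\in\Z^2}e^{-c\dist(z,\partial H)}A^*(z)^2 .
\]
\end{proposition}

\begin{proof}
Choose $c_0>0$ with $K(x)\le Ce^{-3c_0|x|}$. Suppose that $a$ is antisymmetric, $|a(x,y)|\le s|x-y|$, and $\sum_{x,y}e^{-c_0|x-y|}a(x,y)^2\le s^2$. Lemma \ref{permanent}, applied to $\pm c_0a/s$, gives
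\[
\E_\Lambda\exp\Big(\frac{c_0}s\Big|\sum_xa(x,\sigma(x))\Big|\Big)\le C .
\]
The same bound holds under $\PP$, by truncating $a$ and using Fatou's lemma.

For $a(x,y)=\int_{[x,y]}A\cdot dl$, we have $a(x,y)^2\le|x-y|^2\sum_zA^*(z)^2$, where the sum is over the cells that meet $[x,y]$ at a point where $A\ne0$. So we may take $s=C\|A\|_*$. For the last claim, set $a(x,y)=0$ when $x,y\in H$. Any other segment that contributes through the cell of $z$ has length at least $\dist(z,\partial H)-\sqrt2$.
\end{proof}

\section{Proofs of the main results}

We first show that the flux along a thin rectangle has an asymptotically deterministic conditional variance. We then identify the limiting covariance. Together, these facts give a differential equation for the characteristic function of the limit.

\subsection{Flux along thin rectangles}\label{thin}

Let $(u,v)$ be one of the two frames $(e_1,e_2)$ and $(e_1+e_2,e_2-e_1)$. In this subsection, all side lengths are powers of two that are at least $1$. Define
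\[
X(\ell,m):=\frac{J(v\one_R)}{|v|^2\sqrt{\ell m}},\qquad R:=\{su+tv:0\le s<\ell,\ 0\le t<m\},
\]
and $V(\ell,m):=\E[X(\ell,m)^2]$. Proposition \ref{moments} gives $\|X(\ell,m)\|_4\le C$. For $z\in\Z^2$, let $\tau_z$ be the shift of random variables for which $\tau_zJ(A)=J(A(\cdot-z))$.

Fix $B\in C_c^\infty(\R^2;\R^2)$, and let $\Gamma$ be any shift of $e^{iJ(B_n)}$. We call a random variable $F$ \textbf{slow} if $|F|=1$ and
\[
\|F-\tau_zF\|_2\le C\sqrt{|z|/n}\qquad\text{for all }z\in\Z^2 .
\]
By Proposition \ref{moments}, $\Gamma$ is slow. It stays slow, with a uniform constant, if its vector field is restricted to a half-plane. Products of two slow variables are slow, as are conjugates and reflections. When $B=0$, we may take $n=\infty$.

\begin{lemma}\label{length}
Let $\ell\le m\le n$, $X=X(\ell,m)$, and $X'=\tau_{-jmv}X$ for an integer $j\ge1$. Then $|\E[\Gamma XX']|\le C(\ell/m)^{1/4}$.
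\end{lemma}

\begin{proof}
We reflect in the boundary of $H:=\{su+tv:s+t>0\}$, which is a mirror for both frames. Write $\Gamma=\Gamma_1\Gamma_2$ by splitting the vector field into its parts inside and outside $H$. The rectangle of $X$ lies in $\overline H$, and that of $X'$ meets $H$ at most in a triangle with sides $O(\ell)$. By Proposition \ref{moments}, Proposition \ref{RP} applies to $\Gamma_1X$ and $\Gamma_2X'$ with $\delta=C(\ell/m)^{1/2}$. It therefore suffices to bound $\cN(\Gamma_1X)$ and $\cN(\Gamma_2X')$.

Each of these has the form $\E[FYY']$, where $F$ is slow, $Y$ is a shift of $X$, and $Y'=\Theta Y$. The long side of the rectangle of $Y'$ is parallel to $u$. Let $N:=\lfloor\sqrt{m/\ell}\rfloor$, and let $z=k\ell u$ with $0\le k<N$. Then
\[
\|Y'-\tau_zY'\|_4+\|F-\tau_zF\|_2\le C\sqrt{N\ell/m}\le C(\ell/m)^{1/4}.
\]
By stationarity and H\"older's inequality, $\E[FYY']=\E[F(\tau_zY)Y']+O((\ell/m)^{1/4})$. Now average over $k$. The $N$ rectangles of the variables $\tau_zY$ are disjoint and adjacent, so the average of these variables has $L^2$ norm at most $CN^{-1/2}$ by Proposition \ref{moments}.
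\end{proof}

We have $X(\ell,2m)=2^{-1/2}(X+\tau_{mv}X)$ with $X=X(\ell,m)$. Square this identity, apply Lemma \ref{length} to the cross term, and iterate. For $\ell\le m_0\le m\le n$, we get
\begin{equation}\label{blocks}
\Big|\E[\Gamma X(\ell,m)^2]-\frac{m_0}m\sum_{0\le j<m/m_0}\E\big[\Gamma\,\tau_{jm_0v}X(\ell,m_0)^2\big]\Big|\le C(\ell/m_0)^{1/4}.
\end{equation}
Taking $\Gamma=1$, we see that $V(\ell,\infty):=\lim_mV(\ell,m)$ exists, and
\begin{equation}\label{Vrate}
|V(\ell,m)-V(\ell,\infty)|\le C(\ell/m)^{1/4}\qquad(\ell\le m).
\end{equation}

Next we double the width. For the rest of this subsection, $\Theta$ and $\cN$ refer to the mirror $\R v$, with $H=\{su+tv:s>0\}$. Write $X_\ell:=X(\ell,m)$. Then $X_{2\ell}=2^{-1/2}(X_\ell+\tau_{\ell u}X_\ell)$. The vector fields of $-\Theta X_\ell$ and $\tau_{-\ell u}X_\ell$ differ only on two segments, so these variables differ by $O(\ell^{-1/2})$ in $L^4$. Consequently, for slow $F$,
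\begin{equation}\label{width}
\E[FX_\ell^2]-\E[FX_{2\ell}^2]=\E[FX_\ell\,\Theta X_\ell]+O\big(\ell^{-1/2}+(\ell/n)^{1/2}\big).
\end{equation}
By Proposition \ref{moments}, $X_\ell$ is within $C\ell^{-1/2}$ of $L^2(\mathcal F_H)$. Taking $F=1$ and using Proposition \ref{RP}, we get $V(2\ell,\infty)\le V(\ell,\infty)+C\ell^{-1/2}$. Hence the limit
\begin{equation}\label{kappa}
\kappa_u:=\lim_{\ell\to\infty}V(\ell,\infty)
\end{equation}
exists. We define $\kappa:=\kappa_{e_1}$.

\begin{lemma}\label{condvar}
Let $(u,v)=(e_1,e_2)$. Assume that $B$ vanishes outside $H$ and that $\Gamma$ is a vertical shift of $e^{iJ(B_n)}$. Let $\eps\le\mu\le1$ be powers of two. Then, as $n\to\infty$ along powers of two,
\[
\limsup_{n}\big|\E[\Gamma X(\eps n,\mu n)^2]-\kappa\,\E[\Gamma]\big|\le C(\eps/\mu)^{1/8}.
\]
\end{lemma}

\begin{proof}
Put $m=\mu n$ and fix $\ell_0$. All sums below run over powers of two $\ell$ with $\ell_0\le\ell<\eps n$. Let
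\[
\eta:=|V(\ell_0,m)-V(\eps n,m)|+\ell_0^{-1/2}+\eps^{1/2}.
\]
Summing \eqref{width} with $F=1$, and then with $F=\Gamma\,\overline{\Theta\Gamma}$, gives
\[
\sum_\ell\cN(X_\ell)\le C\eta,\qquad\sum_\ell\cN(\Gamma X_\ell)\le C .
\]
Now sum \eqref{width} with $F=\Gamma$, and apply \eqref{CS} with $U=\Gamma X_\ell$, $U'=\Theta X_\ell$ and $\delta=C\ell^{-1/2}$. For $0<t\le1$,
\[
\big|\E[\Gamma X_{\eps n}^2]-\E[\Gamma X_{\ell_0}^2]\big|\le\frac t2\sum_\ell\cN(\Gamma X_\ell)+\frac1{2t}\sum_\ell\cN(X_\ell)+\frac{C\eta}t\le Ct+\frac{C\eta}t .
\]
So the left side is at most $C\sqrt\eta$. By \eqref{Vrate} and \eqref{kappa},
\[
\limsup_n\eta\le|V(\ell_0,\infty)-\kappa|+\ell_0^{-1/2}+C(\eps/\mu)^{1/4}.
\]

It remains to treat the fixed width $\ell_0$. For fixed $m_0$, the averages of $\tau_{jm_0v}X(\ell_0,m_0)^2$ converge in $L^1$ to $V(\ell_0,m_0)$, because $\PP$ is mixing. Letting $n\to\infty$ and then $m_0\to\infty$ in \eqref{blocks}, we get $\E[\Gamma X_{\ell_0}^2]-V(\ell_0,\infty)\E[\Gamma]\to0$. Let $\ell_0\to\infty$ to conclude.
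\end{proof}

\subsection{Proof of Theorem \ref{main}}

We prove the theorem in Section \ref{gaussian}, taking for granted a lemma on the covariance. That lemma is proved in Section \ref{covproof}.

\subsubsection{Proof of Theorem \ref{main}}\label{gaussian}

By Proposition \ref{moments}, any sequence of powers of two tending to infinity has a subsequence along which the variables $J(A_n)$ converge jointly in law, for $A$ in a countable dense rational subspace of $C_c^\infty(\R^2;\R^2)$. The limit extends to a linear map $\cJ$ on $L^2(\R^2;\R^2)$ with
\begin{equation}\label{L4}
\|\cJ(A)\|_4\le C\|A\|_2 .
\end{equation}
By approximation, $J(A_n)\to\cJ(A)$ jointly in law, with moments, for all compactly supported Riemann integrable $A$. The law of $\cJ$ is invariant under the symmetries of the square and under dyadic translations, hence under all translations. Since $\sigma$ is a bijection, $\cJ$ vanishes on gradients of test functions. Thus $\cJ(A)=\cJ(\Pi A)$.

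\begin{lemma}\label{cov}
For every $A\in L^2(\R^2;\R^2)$, we have $\E[\cJ(A)^2]=\kappa\|\Pi A\|_2^2$.
\end{lemma}

Write $(x,y)$ for the coordinates of $\R^2$, and put $\Phi(\varphi):=\cJ(\nabla^\perp\varphi)$. Let $B\in L^2(\R^2;\R^2)$ vanish on $\{x<t\}$. We claim that
\begin{equation}\label{first}
\E[\Phi(\chi)e^{i\cJ(B)}]=0\qquad\text{for }\chi\in C_c^\infty(\{x<t\}),
\end{equation}
and that for $\psi\in L^2(\R)$, as $\eps\to0$ along powers of two,
\begin{equation}\label{second}
\eps^{-1}\E\big[\cJ\big(\one_{[t-\eps,t)}(x)\psi(y)e_2\big)^2e^{i\cJ(B)}\big]\to\kappa\|\psi\|_2^2\,\E[e^{i\cJ(B)}].
\end{equation}
By translation invariance and \eqref{L4}, we may assume that $t=0$ and $B\in C_c^\infty(\{x>0\})$.

For \eqref{first}, let $A=\nabla^\perp\chi$ and reflect in $\{x=0\}$. The fields $A$ and $A^\theta$ are divergence-free with disjoint supports, so $\cN(J(A_n))\to0$ by Lemma \ref{cov}. Apply \eqref{CS} to $U=e^{iJ(B_n)}$ and $U'=J(A_n)$, with $\delta=Cn^{-1/2}$. Letting $n\to\infty$, and then letting the parameter of \eqref{CS} tend to $0$, gives \eqref{first}.

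For \eqref{second}, by \eqref{L4} we may take $\psi$ to be a finite sum $\sum_jc_j\mu^{-1/2}\one_{[j\mu,(j+1)\mu)}$, with $\mu\le1$ a power of two. Moving the strip to $[0,\eps)$ changes the left side by $O(\sqrt\eps)$, since $e^{iJ(B_n)}$ is slow. The left side is then the limit of
\[
\E\Big[e^{iJ(B_n)}\Big(\sum_jc_j\,\tau_{j\mu ne_2}X(\eps n,\mu n)\Big)^2\Big].
\]
Lemma \ref{length} handles the cross terms and Lemma \ref{condvar} the diagonal terms. This proves \eqref{second}.

Now fix $\varphi\in C_c^\infty(\R^2)$, and let $|D|:=(-\partial_y^2)^{1/2}$. Let $\varphi_t$ equal $\varphi$ on $\{x\ge t\}$, and equal the harmonic extension $e^{-(t-x)|D|}\varphi(t,\cdot)$ on $\{x<t\}$. On $\{x<t\}$, the field $\nabla^\perp\varphi_t$ is the gradient of a conjugate harmonic function. Extend that function evenly across $\{x=t\}$ and subtract its gradient. This shows that $\Phi(\varphi_t)=\cJ(B)$ for some $B\in L^2$ vanishing on $\{x<t\}$.

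Let $\chi:=\varphi_{t-\eps}-\varphi_t$ and $\psi_t:=(\partial_x-|D|)\varphi(t,\cdot)$. The function $\chi$ is continuous, vanishes on $\{x\ge t\}$, and is $O(1/|z|)$ at infinity. It is therefore a limit in Dirichlet norm of functions in $C_c^\infty(\{x<t\})$, and \eqref{first} applies to it. For $t-\eps\le x<t$, we have $\partial_x\chi=\psi_t+O(\eps)$ in $L^2(dy)$ and $\chi=O(\eps)$ in $H^1(dy)$. On $\{x<t-\eps\}$, $\chi$ is the harmonic extension of its boundary values, so its Dirichlet norm there is $O(\eps)$. Hence, uniformly in $t$,
\begin{equation}\label{strip}
\big\|\nabla^\perp\chi-\one_{[t-\eps,t)}(x)\psi_t(y)e_2\big\|_2\le C\eps .
\end{equation}

Put $w(t):=\E[e^{i\Phi(\varphi_t)}]$. By Taylor's formula, \eqref{L4}, \eqref{first} and \eqref{strip},
\[
w(t-\eps)-w(t)=\E\big[(e^{i\Phi(\chi)}-1)e^{i\Phi(\varphi_t)}\big]=-\tfrac12\E\big[\Phi(\chi)^2e^{i\Phi(\varphi_t)}\big]+O(\eps^{3/2}).
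\]
The right side is $O(\eps)$, so $w$ is Lipschitz. By \eqref{second} and \eqref{strip}, $w'(t)=\frac\kappa2\|\psi_t\|_2^2\,w(t)$ wherever $w$ is differentiable. We have $\varphi_t=0$ for large $t$ and $\varphi_t=\varphi$ for very negative $t$. Therefore
\[
\E[e^{i\Phi(\varphi)}]=\exp\Big(-\frac\kappa2\int\|\psi_t\|_2^2\,dt\Big)=\exp\Big(-\frac\kappa2\|\nabla\varphi\|_2^2\Big),
\]
where the last step is Plancherel's theorem.

The fields $\nabla^\perp\varphi$ are dense in the range of $\Pi$. So $\cJ(A)$ has law $N(0,\kappa\|\Pi A\|_2^2)$ for every $A$ and every subsequence, which proves convergence along powers of two. Any sequence $n\to\infty$ has a subsequence of the form $n=\rho_n2^{j_n}$ with $\rho_n\to\rho\in[1,2]$. For $A\in C_c^\infty$ we then have $\|A_n-(A_\rho)_{2^{j_n}}\|_*\to0$ and $\|\Pi A_\rho\|_2=\|\Pi A\|_2$, so the limit is the same. The theorem follows from \eqref{stokes}, linearity and Proposition \ref{moments}.

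\subsubsection{Proof of Lemma \ref{cov}}\label{covproof}

The covariance of $\cJ$ is bounded, is translation invariant, and vanishes on gradients. Hence there is a bounded function $g\ge0$, with the symmetries of the square, such that
\begin{equation}\label{multiplier}
\E[\cJ(A)^2]=\frac1{(2\pi)^2}\int S(k)\,|k\wedge\hat A(k)|^2\,dk,\qquad S(k):=\frac{g(k)}{|k|^2}.
\end{equation}
We must show that $g=\kappa$. For a frame $(u,v)$, let $(x,y)$ be the orthonormal coordinates along $u$ and $v$, and let $k=(q,p)$ be the dual coordinates.

\paragraph{Part 1: spectral representation.}
Take $A=\alpha(x)\gamma(y)u$ with real $\alpha\in C_c^\infty(0,\infty)$ and $\gamma\in C_c^\infty(\R)$. Propositions \ref{RP} and \ref{moments} give $\E[\cJ(A)\cJ(A^\theta)]\ge0$ for the mirror $\{x=0\}$. With $c_p(x):=\int S(q,p)e^{iqx}dq$, this reads
\[
\int p^2|\hat\gamma(p)|^2\iint\alpha(x)\alpha(x')c_p(x+x')\,dx\,dx'\,dp\ge0 .
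\]
The double integral is even in $p$, and $\gamma$ is arbitrary. Using a countable dense set of $\alpha$, we find that for almost every $p$ the kernel $c_p(x+x')$ is positive semidefinite on $[0,\infty)$.

A bounded continuous function with this property is the Laplace transform of a finite positive measure on $[0,\infty)$ (the Bernstein--Widder theorem, see \cite[Chapter 4]{BCR}). The measure has no atom at $0$, by the Riemann--Lebesgue lemma. Fourier inversion now gives, for almost every $p$, a positive measure $\nu_p$ on $(0,\infty)$ with
\begin{equation}\label{stieltjes}
S(q,p)=\int\frac{\nu_p(d\lambda)}{q^2+\lambda}\qquad\text{for almost every }q .
\end{equation}
By symmetry, the same holds with $q$ and $p$ exchanged.

In particular, $|\partial_qS|\le2S/|q|$ in the sense of distributions on $\{q\neq0\}$. This holds for each of the four mirror directions, and any $k\ne0$ is orthogonal to at most one of them. So $S$ has a locally Lipschitz version on $\R^2\setminus\{0\}$, which we use from now on. By \eqref{stieltjes} and continuity, $S$ is nonincreasing in $|p|$, and $q^2S$ is nondecreasing in $|q|$.

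\paragraph{Part 2: values on the mirrors.}
Let $a=\ell|u|$ and $b=m|v|$, where $\ell\le m$ belong to $2^{\Z}$. Let $\mathsf F_a$ be the probability density $2\sin^2(aq/2)/(\pi aq^2)$. Letting $n\to\infty$ in $V(\ell n,mn)$, and using \eqref{Vrate}, \eqref{kappa} and \eqref{multiplier}, we obtain
\[
\Big|\iint q^2S(q,p)\,\mathsf F_a(q)\mathsf F_b(p)\,dq\,dp-\kappa_u\Big|\le C(\ell/m)^{1/4}.
\]
As $m\to\infty$, this becomes $\int g(q,0)\mathsf F_a(q)\,dq=\kappa_u$. The function $g(q,0)=q^2S(q,0)$ is monotone in $|q|$. Letting $\ell\to\infty$ and $\ell\to0$ shows that its limits at $0$ and at $\infty$ both equal $\kappa_u$. Hence
\begin{equation}\label{axes}
g(q,0)=g(0,p)=\kappa_u\qquad\text{for all }q,p\ne0 .
\end{equation}

\paragraph{Part 3: rotation invariance.}
We have $S(q,p)\le S(q,0)=\kappa_u/q^2$. If $\kappa_u=0$ for one frame, then $g=0$, so $\kappa=0$ by \eqref{axes}, and we are done. Assume that both constants are positive.

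For almost every $p$, \eqref{stieltjes} and the Cauchy--Schwarz inequality show that $r\mapsto1/S(\sqrt r,p)$ is concave. Thus
\[
\omega(r):=\frac1{S(\sqrt r,p)}-\frac r{\kappa_u}
\]
is concave and nonnegative on $[0,\infty)$, and hence nondecreasing. Since $\omega(0)=p^2/\kappa_u$, this gives $g\le\kappa_u$ everywhere. The bound holds for both frames, so by \eqref{axes} both constants equal $\kappa$.

Now take the axis frame. On the diagonal $g=\kappa$, which means $\omega(p^2)=\omega(0)$. A concave nondecreasing function with this property is constant. Therefore $g=\kappa$.

\subsection{Proof of Theorem \ref{cycles}}

Call a cycle small if its diameter is at most $\eps n$, and let $J^{\rm s}(A)$ be the contribution of the small cycles to $J(A)$. Those that contribute lie in a fixed finite set. Reversing cycles contained in a finite set preserves every $\PP_\Lambda$, and hence preserves $\PP$. So their orientations are conditionally independent and uniform. For every $A$, this gives
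\begin{equation}\label{signs}
\E[J^{\rm s}(A)^2]=\E\sum_{\gamma\text{ small}}\Big(\oint_\gamma A\cdot dl\Big)^2\le\E[J(A)^2]\le C\|A\|_*^2 .
\end{equation}

Let $A\in C_c^\infty$ satisfy $\curl A=f$. There are $O(\eps^{-2})$ squares $R$ of side $4\eps n$ such that each small cycle meeting the support of $A_n$ lies inside one of them. Let $z_R$ be the center of $R$. For a cycle inside $R$, the integral of $A_n$ equals that of $A^R:=(A_n-A_n(z_R))\one_R$, and $\|A^R\|_*^2\le C\eps^4$. Applying \eqref{signs} to each $A^R$ and summing gives $\E[J^{\rm s}(A_n)^2]\le C\eps^2$. By Stokes' theorem, this is the first claim.

For the second claim, take $A\in C_c^\infty(U)$ with $\curl A\ne0$. By \eqref{jump}, with probability $1-o(1)$ every jump meeting the support of $A_n$ starts in $nU$. If in addition all cycles meeting $nU$ are small, then $J(A_n)=J^{\rm s}(A_n)$. By Theorem \ref{main} and Chebyshev's inequality, the upper limit in question is at most
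\[
\limsup_n\big(\PP(|J(A_n)|\le\delta)+\PP(|J^{\rm s}(A_n)|>\delta)\big)\le C\delta+C\eps^2\delta^{-2}.
\]
Take $\delta=\eps^{2/3}$.

\subsection{Proof of Theorem \ref{transition}}

Under the assumption of (a), choose $c>0$ with $\sum_{x\ne0}K(x)e^{c|x|}<1$. Summing \eqref{jump} over cycles gives $\PP_\Lambda(\diam\mathcal C_x>r)\le Ce^{-cr}$. This event depends on finitely many jumps, so the bound also holds for $\PP$. Theorem \ref{cycles} then forces $\kappa=0$, which proves (a).

For $K_\beta$, part (a) applies when $\cosh\beta>2$. Part (c) applies for small $\beta$, since $G(0)\to\infty$ by recurrence. The last claim of the theorem then follows from (b). It remains to prove (b) and (c).

\subsubsection{A comparison inequality}

Let $D\subset\Z^2$ be finite. For couplings $b_{xy}\ge0$, measures $\nu_x$ on $[0,\infty)$, and an antisymmetric function $\alpha$, put
\[
W(\alpha):=\int\exp\Big(\sum_{\{x,y\}\subset D}b_{xy}r_xr_y\cos\big(\vartheta_y-\vartheta_x+\alpha(x,y)\big)\Big)\prod_{x\in D}\nu_x(dr_x)\,d\vartheta_x ,
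\]
and let $\cV_{b,\nu}(\alpha):=-\frac{d^2}{dt^2}\log W(t\alpha)\big|_{t=0}$. The integrals converge in all the cases used below. We write $\cV_b$ when every $\nu_x$ is the unit mass at $1$. The integral over $\vartheta$ is even in $\alpha$, so
\begin{equation}\label{average}
\cV_{b,\nu}(\alpha)=\text{the mean of }\cV_{(b_{xy}r_xr_y)}(\alpha),
\end{equation}
where $r$ has its marginal law under the integrand of $W(0)$.

The next lemma combines arguments of Ginibre \cite{Gin}, Messager, Miracle-Sol\'e and Pfister \cite{MMP}, and Wells \cite{Wel}.

\begin{lemma}\label{compare}
Let $b\ge b'\ge0$. Assume either that $\nu=\nu'$, or that each $\nu_x$ is uniform on $\{0,1\}$ and each $\nu'_x$ is the unit mass at $1/2$. Then $\cV_{b,\nu}\ge\cV_{b',\nu'}$.
\end{lemma}

\begin{proof}
It suffices to show that $W(0)W'(\alpha)\ge W(\alpha)W'(0)$, and by truncation we may assume that the measures have bounded support. For $e=\{x,y\}$, let
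\[
\lambda_e^\pm:=b_er_xr_y\pm b'_er'_xr'_y,\qquad c_e^\pm:=\tfrac12\big(\cos\nabla_e\vartheta\pm\cos(\nabla_e\vartheta'+\alpha_e)\big).
\]
The difference of the two sides is the integral of $2\exp(\sum_e\lambda_e^+c_e^+)\sinh(\sum_e\lambda_e^-c_e^-)$, which we expand in a power series.

Substitute $\vartheta=\xi-\xi'$ and $\vartheta'=\xi+\xi'$. Then $c_e^+=\cos(\nabla_e\xi+\alpha_e/2)\cos(\nabla_e\xi'+\alpha_e/2)$, and $c_e^-$ is the same product with sines. So each monomial in the $c_e^\pm$ integrates to a square. Each $\lambda_e^\pm$ is a polynomial with nonnegative coefficients in the variables $r_x\pm r'_x$. In both cases of the lemma, $\iint(r+r')^j(r-r')^k\,d\nu_x\,d\nu'_x\ge0$ for all integers $j,k\ge0$. Hence every term is nonnegative.
\end{proof}

\subsubsection{Proof of part (b)}

Let $\Lambda\subseteq D$. Write $\cV_{\Lambda,D}$ for $\cV_{b,\nu}$ with $b_{xy}=2Q(x-y)$ and $\nu_x(dr)=r^{1+2\cdot\one_\Lambda(x)}e^{-r^2}dr$. Fix $A\in C_c^\infty$, and let $\alpha_n(x,y):=\int_{[x,y]}A_n\cdot dl$. We claim that
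\begin{equation}\label{link}
\kappa\|\Pi A\|_2^2=\lim_{n\to\infty}\ \limsup_{\Lambda\uparrow\Z^2}\ \lim_{D\uparrow\Z^2}\cV_{\Lambda,D}(\alpha_n).
\end{equation}
Together with Lemma \ref{compare}, this proves (b).

In the variables $r_xe^{i\vartheta_x}$, $W(\alpha)$ is a Gaussian integral. It is a constant multiple of
\begin{equation}\label{detper}
\det(I-Q^\alpha)^{-1}\,\per\big((I-Q^\alpha)^{-1}\big)_{\Lambda\times\Lambda},\qquad Q^\alpha:=\big(Q(x-y)e^{i\alpha(x,y)}\big)_{x,y\in D}.
\end{equation}
For a path $\omega$ with $|\omega|$ steps, let $Q(\omega)$ be the product of its step weights, and let $\alpha(\omega)$ be the sum of $\alpha$ along it. Expanding \eqref{detper} in paths gives
\begin{equation}\label{paths}
\cV_{\Lambda,D}(\alpha)=\sum_{\omega\text{ closed, in }D}\frac{Q(\omega)}{|\omega|}\alpha(\omega)^2+\E\Big[\Big(\sum_{x\in\Lambda}\alpha(\omega_x)\Big)^2\Big].
\end{equation}
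Here $\omega_x$ is a path in $D$ from $x$ to $\sigma(x)$, and $(\sigma,(\omega_x))$ has law proportional to $\prod_xQ(\omega_x)$. As $D\uparrow\Z^2$, the restriction to $D$ disappears and $\sigma$ has law $\PP_\Lambda$. Given $\sigma$, the paths are independent, and \eqref{jump} shows that $\omega_x=\omega$ with probability at most $Q(\omega)$. If $L(\omega)$ denotes Euclidean length, then $\sum_{\omega\text{ from }x}Q(\omega)e^{cL(\omega)}\le C$.

Close a path $\omega$ from $x$ by a straight segment. By Taylor's formula, the integral of $A_n$ around the resulting polygon is
\[
n^{-2}\curl A(x/n)\cdot(\text{signed area})+O(L(\omega)^3n^{-3}).
\]
Both terms vanish unless $x$ is within distance $L(\omega)$ of the support of $A_n$. So the first term of \eqref{paths} is $O(n^{-2})$. Given $\sigma$, the signed areas of the paths $\omega_x$ are independent. They are also symmetric, as one sees by rotating a path by $\pi$ about the midpoint of its endpoints and reversing it. Hence $\|\sum_x\alpha_n(\omega_x)-J(A_n)\|_2\le C/n$, uniformly in $\Lambda$. By \eqref{jump} and Proposition \ref{moments}, $\E_\Lambda[J(A_n)^2]\to\E[J(A_n)^2]$. Now \eqref{link} follows from Theorem \ref{main}.

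\subsubsection{Proof of part (c)}

For a box $D_0$, write $\cV^0_{D_0}$ for $\cV_b$ with $b=b_0$ on the nearest-neighbor edges of $D_0$ and $b=0$ elsewhere. This is the XY model. Its dual height function $\mathsf h$ is the random integer-valued function on faces that vanishes outside $D_0$ and has weight $\prod_eI_{\nabla\mathsf h(e)}(b_0)$, where $I_j$ is the modified Bessel function. Fourier expansion gives
\[
\cV^0_{D_0}(\alpha)=\E\Big[\Big(\sum_F\mathsf h(F)\,d\alpha(F)\Big)^2\Big],
\]
where $d\alpha(F)$ is the sum of $\alpha$ around the face $F$.

We use the following known form of the Kosterlitz--Thouless transition, which was first established in \cite{FS}. Delocalization of $\mathsf h$ for large $b_0$ is proved in \cite{EL}, and \cite{Lam} shows that delocalization is at least logarithmic.

\begin{proposition}[\cite{EL,Lam}]\label{XY}
There are absolute constants $b_0,c>0$ such that, for all large $m$, the height at a central face of a box $D_0$ of side $m$ has variance at least $c\log m$.
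\end{proposition}

Fix this $b_0$, and let $D_0\subseteq\Lambda\subseteq D$. Take $D$ so large that $G_D:=(I-Q|_{D\times D})^{-1}$ satisfies $G_D(x,x)\ge G(0)/2$ on $\Lambda$.

We first bound the amplitudes $r_x$ from below, using the random walk representation \cite{BFS}. The computation behind \eqref{detper} shows that for $w\ge0$, the mean of $\exp(-\sum_xw_xr_x^2)$ is
\[
\frac{\det(I-Q|_{D\times D})}{\det(I+\operatorname{diag}(w)-Q|_{D\times D})}\ \E\prod_{x\in\Lambda}\prod_{j=0}^{|\omega_x|}\frac1{1+w_{\omega_x(j)}} .
\]
Thus $(r_x^2)$ has the law of a squared Gaussian field plus one independent standard exponential variable for each visit of each path. Given $\sigma$, the numbers of visits of the paths $\omega_x$ to their own starting points are independent and geometric, with means $G_D(x,x)$. So $(r_x^2)_{x\in\Lambda}$ stochastically dominates independent exponential variables of mean $G(0)/2$. Consequently, the indicators $\eta_x:=\one\{Q(e_1)r_x^2\ge2b_0\}$ dominate independent Bernoulli variables with parameter
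\[
\exp\Big(-\frac{4b_0}{Q(e_1)G(0)}\Big)\ \ge\ p_0:=\frac1{1+e^{-16b_0}},
\]
provided that $C_*$ is large enough.

We remove the disorder as Dario and Garban do in \cite{DG}. Let $b(\eta)$ be the couplings $4b_0\eta_x\eta_y$ on the edges of $D_0$, and zero elsewhere. They are at most $2Q(x-y)r_xr_y$, and $\cV_{b(\eta)}(\alpha)$ is increasing in $\eta$ by Lemma \ref{compare}. Consider also the model with coupling $4b_0$ on the edges of $D_0$ and $\nu_x$ uniform on $\{0,1\}$. In that model, each amplitude equals $1$ with conditional probability at most $p_0$ given the others, so the amplitudes are dominated by $\eta$. Applying \eqref{average} to both models, and then the second case of Lemma \ref{compare}, we get
\begin{equation}\label{lower}
\cV_{\Lambda,D}(\alpha)\ge\E\,\cV_{b(\eta)}(\alpha)\ge\cV^0_{D_0}(\alpha).
\end{equation}

By Lemma \ref{compare}, $\cV^0_{D_0}(\alpha)$ increases with $D_0$, and direct differentiation bounds it by $b_0\sum_e\alpha_e^2$. Its limit is therefore a bounded translation invariant quadratic form that vanishes on gradients:
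\[
\cV^0(\alpha)=\int_{[-\pi,\pi]^2}g_0(k)\,\frac{|\widehat{d\alpha}(k)|^2}{|k|^2}\,dk,\qquad0\le g_0\le C .
\]

Suppose that $\kappa=0$. Choose $A$ so that $f=\curl A$ has $\hat f\ne0$ on $\{1\le|k|\le2\}$. On this set, $\widehat{d\alpha_n}(k/n)\to\hat f(k)$ uniformly. By \eqref{link} and \eqref{lower}, $\cV^0(\alpha_n)\to0$, so
\[
\int_{1/n\le|k|\le2/n}g_0(k)|k|^{-2}\,dk\to0 .
\]
Now take a finitely supported $\alpha$ with $d\alpha=\delta_F-\delta_{F'}$, where $F'=F+me_1$. Summing over dyadic annuli gives $\cV^0(\alpha)=o(\log m)$. On the other hand, Proposition \ref{XY}, applied to a box of side $m$ centered at $F$, gives $\cV^0(\alpha)\ge c\log m$. This contradiction proves (c).

\begin{appendices}

\section{Proof of Proposition \ref{limit}}

\paragraph{Convergence.}
Let $\langle\cdot\rangle_\Lambda$ be the law of $\phi_x=r_xe^{i\vartheta_x}$ weighted by $\prod_{x\in\Lambda}|\phi_x|^2$. By \eqref{wick}, for large $\Lambda$ the probability of a given cylinder event is a constant multiple of
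\[
\Big\langle\cos(j\cdot\vartheta)\prod_xr_x^{-k_x}\Big\rangle_\Lambda ,
\]
where $j_x\in\Z$ and $k_x\in\{0,1,2\}$ are finitely supported and do not depend on $\Lambda$.

Since $K\ge cI$, we can write $\phi$ as a Gaussian field plus independent Gaussian noise of variance $c$ at each site. Under $\langle\cdot\rangle_\Lambda$ and given the first field, the $\phi_x$ with $x\in\Lambda$ are independent, with densities at most $C|z|^2$. So replacing each $r_x^{-k_x}$ by $R-(R-r_x^{-k_x})_+$ causes an error that tends to $0$ as $R\to\infty$, uniformly in $\Lambda$. It therefore suffices to prove convergence of $\langle F\rangle_\Lambda$ for
\[
F=\cos(j\cdot\vartheta)\prod_xf_x(r_x),
\]
with finitely many bounded, nonnegative, nondecreasing functions $f_x$.

The restriction of $\phi$ to a finite set $D$ has inverse covariance $G(0)(I-\tilde Q)$, where $\tilde Q(x,y)\ge0$ is the weight of paths from $x$ to $y$ with at least one step and no intermediate visit to $D$. So $\langle\cdot\rangle_\Lambda$ is a ferromagnet with rotation invariant single-site measures. Ginibre's inequality \cite{Gin} states that under such a measure, functions of the above form (bounded or not) are nonnegatively correlated. Applied to $F$ and $r_z^2$, it gives $\langle F\rangle_{\Lambda\cup\{z\}}\ge\langle F\rangle_\Lambda$.

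Hence the limit exists and does not depend on the way $\Lambda$ increases, which gives the stated invariances. By \eqref{jump}, both $\sigma(x)$ and $\sigma^{-1}(x)$ are tight. So the limit is a probability measure on bijections.

\paragraph{Mixing.}
Let $\rho(x,y):=Z_\Lambda(K;\{x\},\{y\})/Z_\Lambda$. Following McBryan and Spencer \cite{MS}, apply Lemma \ref{permanent} with $a(z,z')=\xi(z')-\xi(z)$, where
\[
\xi(z):=\eps\Big(\log\frac{1+|x-y|}{1+|x-z|}\Big)_+ .
\]
The left side of the lemma equals $Z_\Lambda\,\rho(x,y)(1+|x-y|)^\eps$. For small $\eps$, the exponent on the right side is at most $C\eps^2\log(2+|x-y|)$. Thus
\begin{equation}\label{decay}
\rho(x,y)\le C(1+|x-y|)^{-c}.
\end{equation}

Let $\sigma,\sigma'$ be independent samples from $\PP_\Lambda$, viewed as perfect matchings between a set of sources and a set of targets. Their union consists of alternating cycles. Suppose that distinct sources $x,x'$ lie on the same one, and put $y=\sigma(x)$ and $y'=\sigma'(x')$. Delete the edge $(x,y)$ from $\sigma$ and the edge $(x',y')$ from $\sigma'$, and exchange the two matchings along the remaining arc from $y$ to $y'$. We obtain a matching that misses $x,y'$ and a matching that misses $x',y$. For fixed $y,y'$, this map is injective. So the probability that $x,x'$ lie on the same alternating cycle is at most
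\[
\sum_{y,y'}K(x-y)K(x'-y')\rho(x,y')\rho(x',y)\le C|x-x'|^{-c},
\]
by \eqref{decay}.

Let $F,F'$ be indicators of cylinder events whose source sets $S,S'$ are disjoint. Exchanging $\sigma$ and $\sigma'$ on the alternating cycles that meet $S'$ preserves their joint law. Unless one of these cycles also meets $S$, the exchange reverses the sign of $F(\sigma)(F'(\sigma)-F'(\sigma'))$. Hence
\[
|\mathrm{Cov}_\Lambda(F,F')|\le C|S||S'|\dist(S,S')^{-c}.
\]
Letting $\Lambda\uparrow\Z^2$ shows that $\PP$ is mixing.

\end{appendices}

\end{document}
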